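\documentclass[10pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Int}{\operatorname{Int}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Nonlinear and inhomogeneous crystalline flows]{Existence and uniqueness for nonlinear and inhomogeneous crystalline curvature flows}
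\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the level set flow of the law $V=-F(x,t,\nu,\kappa_\phi)$ is well posed in every dimension, for every convex surface tension $\phi$ and every uniformly continuous initial datum. The surface tension need not be smooth, polyhedral or even. It may depend on the position, under conditions that keep its singular directions fixed. The function $F$ may be nonlinear and degenerate in the curvature, nonconvex in the normal, and position dependent. Solutions are defined by comparison with semiconcave barriers, and are stable under locally uniform approximation of the data. When $F$ is invertible in the curvature, the Almgren--Taylor--Wang scheme, suitably extended, converges to this flow up to fattening.

\smallskip\noindent 2020 Mathematics Subject Classification: 53E10, 35D40, 35K67, 49Q20.
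\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is concerned with evolutions $t\mapsto E(t)$ of subsets of $\R^N$ that formally obey the law
\begin{equation}\label{law}
V=-F\bigl(x,t,\nu,\kappa_\phi\bigr),\qquad \kappa_\phi\in\Div\bigl(\pa_p\phi(x,\nu)\bigr).
\end{equation}
Here $\nu$ is the outer unit normal to $\pa E(t)$ and $V$ is the normal velocity. The \emph{surface tension} $\phi(x,p)$ is convex and positively one-homogeneous in $p$, and $F$ is nondecreasing in the curvature $\kappa_\phi$. The most studied instance is
\begin{equation}\label{linear}
V=-\psi(\nu)\bigl(\kappa_\phi+g(x,t)\bigr),
\end{equation}
with a \emph{mobility} $\psi$ and a \emph{forcing term} $g$. Laws of this kind come from crystal growth \cite{Taylor}. There $\phi$ is often \emph{crystalline}, that is, piecewise linear.

For smooth $\phi$, two classical methods continue the motion past singularities. The \emph{level set approach} \cite{ES,CGG,GGIS,Giga} moves all the sublevel sets of a function at once, and yields a unique viscosity solution of a degenerate parabolic equation. The \emph{minimizing movements} scheme of Almgren, Taylor and Wang \cite{ATW} and of Luckhaus and Sturzenhecker \cite{LS} (the ATW scheme) solves a variational problem at each time step. Its limits, the \emph{flat flows}, agree with the level set flow unless a level set fattens. Chambolle, De Gennaro and Morini \cite{CDM} proved this for smooth position dependent surface tensions and convex mobilities. De Gennaro \cite{DG} treated laws that are nonlinear in the curvature.

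When $\phi$ is not differentiable, the curvature involves a selection of $\pa_p\phi$ and becomes nonlocal. The planar case was treated in \cite{GG}. In arbitrary dimension there are two theories, and neither contains the other.

The first is due to Chambolle, Morini, Novaga and Ponsiglione \cite{CMNP}, following \cite{CMP}; see also \cite{CMNP2}. It covers every norm $\phi$ and unbounded sets, and it includes the convergence of the ATW scheme. It requires the law to be \eqref{linear} with $\psi$ a norm. For a general $\psi$ the solution is defined only as a limit of solutions with special mobilities.

The second is the viscosity theory of Giga and Po\v{z}\'ar \cite{GP1,GP2,GP3}. It allows nonlinear laws $V=-F(\nu,\kappa_\phi+g(x,t))$, with $F$ Lipschitz in the curvature when a nonuniform forcing is present. It requires $\phi$ to be purely crystalline and the front to be compact.

We refer to \cite{GPs} for a survey and to \cite{ADMS} for a recent account. To our knowledge, well-posedness was open for a general convex $\phi$ as soon as the mobility is nonconvex or the law is nonlinear. Moreover, neither theory constructs the flow when the mobility or the surface tension depends on $x$. The lack of a formulation with a comparison principle for inhomogeneous crystalline flows is pointed out in \cite{CDM}.

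We treat these cases together. The assumptions are listed in Section~\ref{sec:prel}. For a law $V=-F(t,\nu,\kappa_\phi)$ with $\phi$ independent of $x$, they only ask that $\phi$ be convex and positive on the unit sphere and that $F$ be continuous and monotone. They also cover
\[
V=-m(x,t,\nu)\bigl(\kappa_\phi+g(x,t,\nu)\bigr),\qquad \phi(x,p)=\sum_i a_i(x)\phi_i(p),
\]
where $m\ge0$, the functions $\sqrt m$ and $g$ are Lipschitz in $x$, the weights $a_i$ are positive and $C^{1,1}$, and the $\phi_i$ are arbitrary norms. The main results are Theorems~\ref{th:main} and~\ref{th:ATW}. They show that every uniformly continuous initial datum generates a unique level set flow, with the following properties.
\begin{itemize}
\item[(i)] (Intrinsic formulation and comparison): The flow is characterized without any approximation of the data, and comparison holds for semicontinuous sub- and supersolutions.
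\item[(ii)] (Stability): The flow depends continuously on $\phi$, $F$ and the initial datum, for locally uniform convergence.
\item[(iii)] (Geometricity and generic non-fattening): The evolution of a sublevel set depends on that set only, and at most countably many levels fatten.
\item[(iv)] (Convergence of the ATW scheme): If $F$ is invertible in the curvature, the scheme converges to the flow up to fattening, for any choice of the minimizers.
\item[(v)] (Consistency): For $F$ of at most linear growth, the flow is the classical viscosity solution when $\phi$ is smooth. Consequently it agrees with the flows of \cite{CMNP} and \cite{GP3} where both are defined.
\end{itemize}
Two limitations should be stated. First, we assume that $F$ is uniformly continuous in time, whereas the forcing in \cite{CMNP} is only measurable in time. This is the one respect in which the hypotheses of \cite{CMNP} are weaker than ours, and Remark~\ref{rm:meas} closes the gap only in part. Second, we do not treat surface tensions whose facet directions rotate with $x$.

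Let us describe the method. The proof of comparison avoids any analysis of facets. After doubling the variables, we insert between the subsolution and the supersolution a single function $w$, which solves a resolvent equation for $\Div\pa_p\phi(x,\nabla w)$. At a near-contact point, $w$ lies either below or above the midpoint of the two. In the first case it is a test function for the subsolution, and in the second for the supersolution. In both cases the resolvent equation bounds its curvature in the right direction. Dependence on $x$ is handled by a second ingredient: eroding $w$ by a Wulff shape of radius $\delta$ lowers a curvature $k$ by an amount of order $\delta k^2$, for every convex $\phi$.

Several ideas are borrowed. Solutions defined through barriers go back to De Giorgi; see \cite{BN,BS98}. Resolvents are used to perturb test functions in \cite{GGP,GP1}, and their use in comparison arguments is familiar from nonlinear semigroup theory; see \cite{FK}. The doubling of variables and the matrix inequality of Lemma~\ref{lm:matrix} follow \cite{CIL}. The erosion estimate is a crystalline counterpart of the propagation of Laplacian bounds by the Hopf--Lax semigroup; see \cite{MS}. Existence is obtained by Ishii's version of Perron's method \cite{Ishii}, and the scheme is analyzed with relaxed limits as in \cite{BS91,CDM}.

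The paper is organized as follows. Section~\ref{sec:form} contains the assumptions and the notion of solution. In Section~\ref{sec:res} we study the resolvent problem and use it to construct barriers. The comparison principle is proved in Section~\ref{sec:comp}. Section~\ref{sec:ex} establishes existence, uniqueness and stability, and Section~\ref{sec:ATW} deals with minimizing movements.

\section{A barrier formulation of the curvature flows}\label{sec:form}

\subsection{Preliminaries}\label{sec:prel}
We assume throughout that, for some $\Lambda\ge1$ and all $x,y\in\R^N$:
\begin{itemize}
\item[A1)] $\phi(x,\cdot)$ is convex and positively one-homogeneous, and $\Lambda^{-1}|p|\le\phi(x,p)\le\Lambda|p|$;
\item[A2)] the function $(1+\Lambda\min\{|x-y|,1\})\,\phi(y,\cdot)-\phi(x,\cdot)$ is convex;
\item[A3)] $\phi$ is differentiable in $x$, the map $\nabla_x\phi(x,\cdot)$ is $\Lambda$-Lipschitz, and $\nabla_x\phi(x,\cdot)-\nabla_x\phi(y,\cdot)$ is $\Lambda|x-y|$-Lipschitz.
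\end{itemize}
Conditions A2) and A3) are void if $\phi$ is independent of $x$. They hold for finite sums $\sum a_i(x)\phi_i(p)$, where $a_i\in W^{2,\infty}(\R^N)$, $\inf a_i>0$, and the $\phi_i\ge0$ are convex and one-homogeneous. They also hold for uniformly elliptic surface tensions with three bounded derivatives on $\R^N\times S^{N-1}$. We denote by $W:=\pa_p\phi(0,0)$ the \emph{Wulff shape} at the origin, so that $0\in W\subset\overline B_\Lambda$.

We fix $\iota\in\{0,1\}$, where \emph{the choice $\iota=0$ is allowed only if $\phi$ is independent of $x$}. On the function $F:\R^N\times[0,\infty)\times S^{N-1}\times\R\to\R$ we assume, for every $T>0$:
\begin{itemize}
\item[F1)] $F(x,t,\nu,k)$ is nondecreasing in $k$, and it is bounded and uniformly continuous on $\R^N\times[0,T]\times S^{N-1}\times[-k_0,k_0]$ for every $k_0>0$;
\item[F2)] for every $c\in(0,1)$ there is $L>0$ such that
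\[
F(x,t,\nu,k-e)-F(y,t,\nu,k+e)\le L\delta,\qquad\text{where } e:=\delta\Bigl(ck^2-\frac{\iota}{c}\Bigr),
\]
whenever $0<\delta\le1$, $|x-y|\le\delta/c$, $t\le T$, $\nu\in S^{N-1}$ and $k\in\R$.
\end{itemize}
We extend $F$ to $t<0$ by its value at $t=0$.

\begin{remark}[Examples]
Condition F2) plays the role of the structure condition of \cite{CIL}. Let $m$ and $g$ be bounded and uniformly continuous functions of $(x,t,\nu)$, with $g$ uniformly Lipschitz in $x$.

(a) If $\iota=0$ and $F$ is independent of $x$, then F2) follows from monotonicity.

(b) Let $F=F_0(t,\nu,k+g)$, where $F_0$ is continuous, and nondecreasing and locally Lipschitz in the last variable, locally uniformly in $(t,\nu)$. No growth condition is needed. The two arguments of $F_0$ in F2) differ by $-2e+g(x,t,\nu)-g(y,t,\nu)\le\delta(C-2ck^2)$. For large $|k|$ this is negative, and for bounded $k$ the local Lipschitz bound applies.

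(c) Let $F=m\,(k+g)$, where $m\ge0$ and $\sqrt m$ is uniformly Lipschitz in $x$. Set $S^2:=m(x,t,\nu)+m(y,t,\nu)$. The left-hand side of F2) is at most $\delta(CS|k|-cS^2k^2+C)\le C'\delta$.
\end{remark}

Set $H(x,t,p,k):=|p|F(x,t,p/|p|,k)$ for $p\ne0$, and $H(x,t,0,k):=0$. This function is continuous. Formally, the sublevel sets of $u$ move by \eqref{law} when
\begin{equation}\label{pde}
\pa_tu=H(x,t,\nabla u,\Delta_\phi u),\qquad \Delta_\phi u:=\Div\pa_p\phi(x,\nabla u).
\end{equation}
Replacing $u$ by $-u$ replaces $(\phi,F)$ by
\[
\check\phi(x,p):=\phi(x,-p),\qquad \check F(x,t,\nu,k):=-F(x,t,-\nu,-k).
\]
These satisfy the same assumptions. Arguments ``by symmetry'' refer to this change.

We write $(\phi_n,F_n)\to(\phi,F)$ if the convergence is locally uniform and every pair satisfies the above assumptions with the same $\Lambda$ and $\iota$. The constants in F1) and F2) may depend on $n$. The \emph{upper relaxed limit} of a sequence $u_n$ is the supremum of $\limsup_n u_n(x_n,t_n)$ over all $(x_n,t_n)\to(x,t)$. The lower relaxed limit is defined symmetrically.

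\subsection{The barrier formulation}
Let $w$ be locally Lipschitz and $f$ continuous in an open set $\Omega\subset\R^N$. We write $\Delta_\phi w\le f$ in $\Omega$ if there is a measurable field $z$ with
\[
z(x)\in\pa_p\phi(x,\nabla w(x))\ \text{ a.e.},\qquad \Div z\le f\ \text{ in }\mathcal D'(\Omega).
\]
Note that $|z|\le\Lambda$, and that no minimality is required of $z$.

\begin{definition}\label{def:barrier}
A locally semiconcave function $\vp$ on an open set $\OO\subset\R^N\times\R$ is an \emph{upper barrier} if there are $f\in C(\OO)$ and $\eta>0$ such that
\begin{itemize}
\item[(a)] for every $t$, $\Delta_\phi\vp(\cdot,t)\le f(\cdot,t)$ in $\{x:(x,t)\in\OO\}$;
\item[(b)] $\pa_t\vp\ge H(x,t,\nabla\vp,f)+\eta$ almost everywhere in $\OO$.
\end{itemize}
It is a \emph{lower barrier} if $-\vp$ is an upper barrier for $(\check\phi,\check F)$.
\end{definition}

Taking limits of gradients, we see that at every point of $\OO$ an upper barrier has a supergradient $(p,a)\in\R^N\times\R$ with
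\begin{equation}\label{supergrad}
a\ge H(x,t,p,f(x,t))+\eta.
\end{equation}
In particular (b) holds at every point of differentiability, and $\vp$ has no local minimum.

\begin{definition}\label{def:sol}
A locally bounded upper semicontinuous function $u$ on $\R^N\times[0,\infty)$ is a \emph{subsolution} if
\begin{equation}\label{maxpr}
\max_D\,(u-\vp)=\max_{\pa D}\,(u-\vp)
\end{equation}
for every upper barrier $\vp$ on an open set $\OO$ and every nonempty compact set $D\subset\OO\cap\{t>0\}$. It is a \emph{supersolution} if $-u$ is a subsolution for $(\check\phi,\check F)$. A \emph{solution} is both.
\end{definition}

\subsection{First properties}

\begin{lemma}\label{lm:basic}
\begin{itemize}
\item[(i)] The upper relaxed limit of a locally bounded sequence of subsolutions is a subsolution. So is the upper semicontinuous envelope of the supremum of a locally bounded family of subsolutions.
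\item[(ii)] If $u$ is a subsolution and $\theta:\R\to\R$ is continuous and nondecreasing, then $\theta\circ u$ is a subsolution. So is $\chi_{\{u\ge s\}}$ for every $s$.
\item[(iii)] A lower barrier satisfies \eqref{maxpr} on the compact subsets of its domain. Constants are solutions.
\item[(iv)] Let $u$ be a subsolution and $\underline\vp$ a lower barrier on $\OO\subset\{t>0\}$. Assume that $\{\underline\vp>u\}$ is contained in a subset of $\OO$ that is closed in $\R^N\times(0,\infty)$. Then the function $\tilde u$, equal to $\max\{u,\underline\vp\}$ in $\OO$ and to $u$ elsewhere, satisfies \eqref{maxpr}.
\end{itemize}
\end{lemma}

\begin{proof}
(i) If \eqref{maxpr} fails for the limit, or for the envelope, then it fails for some member of the sequence or of the family.

(ii) Let first $\theta$ be a smooth diffeomorphism of $\R$. Suppose that $m:=\max_D(\theta\circ u-\vp)$ is not attained on $\pa D$. Then the maximum of $u-\theta^{-1}(\vp+m)$ over $D$ is not attained on $\pa D$ either. By homogeneity, $\theta^{-1}(\vp+m)$ is an upper barrier near $D$, with the same $z$ and $f$. This is a contradiction. The other cases follow from (i) by approximation.

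(iii) Let $\underline\vp$ be a lower barrier, with data $\underline z,\underline f$, and let $\vp$ be an upper barrier, with data $z,f$. Suppose that the set $Z$ where $\underline\vp-\vp$ attains its maximum $m$ over $D$ does not meet $\pa D$. On $Z$ both functions are differentiable, with the same gradient $(p,a)$. Hence $H(x,t,p,\underline f)>a>H(x,t,p,f)$, and so $\underline f>f$ on $Z$ and near $Z$. Fix a time slice that meets $Z$. On this slice let $\vartheta:=(\underline\vp-\vp-m+\e)^+\chi_D$. For small $\e$, the monotonicity of $\pa_p\phi$ gives the contradiction
\[
0<\int(\underline f-f)\,\vartheta\,dx\le-\int(\underline z-z)\cdot\nabla\vartheta\,dx\le0 .
\]
The functions $\mathrm{const}-\eta t$ are lower barriers, with $z=0$ and $f=0$. So constants are subsolutions by (i), and supersolutions by symmetry.

(iv) Suppose that the set $Z$ of maximum points of $\tilde u-\vp$ in $D$ does not meet $\pa D$. Since $u\le\tilde u$ and $u$ is a subsolution, we have $u<\tilde u$ on $Z$. Thus $Z$ is a compact subset of $\OO$ on which $\tilde u=\underline\vp$. This contradicts (iii) on a small compact neighborhood of $Z$.
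\end{proof}

\section{The resolvent problem and the construction of barriers}\label{sec:res}

\subsection{Smooth approximations}
Let $\varrho_\e$, $0<\e\le1$, be an even mollifier supported in $B_\e$. Set
\[
\phi^\e(x,p):=(\phi(x,\cdot)*\varrho_\e)(p)+\frac\e2|p|^2,\qquad A_x(p):=D^2_p\phi^\e(x,p),\qquad l(x,p):=\sum_i\pa_{x_i}\pa_{p_i}\phi^\e(x,p).
\]
For $w\in C^2$ we have $\Div\nabla_p\phi^\e(x,\nabla w)=\LL(x,\nabla w,D^2w)$, where $\LL(x,p,X):=\tr(A_x(p)X)+l(x,p)$. By A2) and A3),
\begin{equation}\label{coeff}
A_x\le(1+\iota\Lambda\min\{|x-y|,1\})A_y,\qquad |l|\le\iota N\Lambda,\qquad |l(x,p)-l(y,p)|\le\iota N\Lambda|x-y|.
\end{equation}
The point of the next lemma is that its constant does not depend on $\e$.

\begin{lemma}\label{lm:matrix}
There is $C_1=C_1(N,\Lambda)\ge1$ such that the following holds for all $\delta>0$, all $x,y,p$, and all symmetric matrices $X,Y$.
\begin{itemize}
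\item[(i)] If $\pm X\le\delta^{-1}A_0(p)^{-1}$, then $\pm\LL(x,p,X)\le C_1(1+1/\delta)$.
\item[(ii)] Assume that
\begin{equation}\label{matrix}
X\alpha\cdot\alpha-Y\alpha'\cdot\alpha'\le\delta^{-1}A_0(p)^{-1}(\alpha-\alpha')\cdot(\alpha-\alpha')\qquad\text{for all }\alpha,\alpha'\in\R^N.
\end{equation}
Then for every $\theta\in[0,2]$,
\[
\LL(x,p,X)\le\theta^2\LL(y,p,Y)+C_1\Bigl(\frac{(1-\theta)^2}{\delta}+\iota\frac{|x-y|^2}{\delta}+\iota\delta\Bigr).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from $A_x\le(1+\Lambda)A_0$ and the bound on $l$. For (ii), diagonalize $A_x$ and $A_y$ simultaneously:
\[
A_y=\sum_i e_i\otimes e_i,\qquad A_x=\sum_i d_i^2\,e_i\otimes e_i,\qquad d_i>0.
\]
By \eqref{coeff} we have $|d_i-1|\le\iota\Lambda|x-y|$ and $A_0^{-1}e_i\cdot e_i\le(1+\Lambda)A_y^{-1}e_i\cdot e_i=1+\Lambda$. Take $\alpha=d_ie_i$ and $\alpha'=\theta e_i$ in \eqref{matrix} and sum over $i$. This gives
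\[
\tr(A_xX)\le\theta^2\tr(A_yY)+\frac{2N(1+\Lambda)}{\delta}\bigl((1-\theta)^2+\iota\Lambda^2|x-y|^2\bigr).
\]
Moreover $l(x,p)-\theta^2l(y,p)\le\iota N\Lambda(|x-y|+3|1-\theta|)$. We conclude by Young's inequality.
\end{proof}

\subsection{The resolvent problem}

\begin{proposition}\label{pr:res}
Let $0<\lambda\le1/(16C_1)$, and let $q$ be bounded and $\ell$-Lipschitz on $\R^N$. There is a unique bounded Lipschitz function $w=:J_\lambda q$ such that
\begin{equation}\label{res}
w-\lambda\Div z=q\quad\text{in }\mathcal D'(\R^N)\qquad\text{for some }z\text{ with }z\in\pa_p\phi(x,\nabla w)\text{ a.e.}
\end{equation}
Moreover:
\begin{itemize}
\item[(i)] $\|\nabla w\|_\infty\le C$ and $\|w-q\|_\infty\le C\sqrt\lambda$, with $C=C(N,\Lambda,\ell)$;
\item[(ii)] $w$ is the locally uniform limit, as $\e\to0$, of uniformly bounded $C^2$ solutions $w^\e$ of $w^\e-\lambda\LL(x,\nabla w^\e,D^2w^\e)=q$;
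\item[(iii)] $w$ depends continuously on $(\phi,q)$ for locally uniform convergence, as long as $\Lambda$, $\ell$ and $\|q\|_\infty$ stay bounded and $\lambda$ is fixed.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1} (Uniqueness). We use the cut-off argument of \cite{CMP,CMNP}. Let $w_1,w_2$ be two solutions, $v:=(w_1-w_2)^+$ and $m:=N+1$. Test the difference of the equations with $v^{m-1}\vartheta^m$, where $0\le\vartheta\in C_c^\infty$. Monotonicity and H\"older's inequality give $\|v\vartheta\|_{L^m}\le2\Lambda m\lambda\|\nabla\vartheta\|_{L^m}$. Dilating $\vartheta$ makes the right-hand side tend to zero, since $m>N$. So $v=0$.

\emph{Step 2} (Estimates). For fixed $\e$ the equation in (ii) is uniformly elliptic and in divergence form, and $\nabla_p\phi^\e$ has bounded Lipschitz derivatives. We solve the Dirichlet problem on large balls and use the maximum principle and the interior estimates \cite[Chapters 13--15]{GT}. This gives a solution $w^\e$ with $|w^\e|\le\|q\|_\infty+\lambda N\Lambda$ and with finite $C^{2,\alpha}(\R^N)$ norm for some $\alpha>0$.

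Let $\gamma^*$ be the Legendre transform of $\gamma(p):=\phi^\e(0,p)+|p|^2/2$. For $\delta>0$ set $\Phi(\xi):=\delta\gamma^*(\xi/\delta)$. Since $|p|^2/2\le\gamma(p)\le2|p|^2+C$, we have
\[
\frac{|\xi|^2}{8\delta}-C\delta\le\Phi(\xi)\le\frac{|\xi|^2}{2\delta},\qquad D^2\Phi\le\delta^{-1}A_0(\nabla\Phi)^{-1}.
\]
At a maximum point of $w^\e(x)-w^\e(y)-\Phi(x-y)$, both gradients equal $p=\nabla\Phi(x-y)$ and the Hessians satisfy \eqref{matrix}. If the supremum is not attained, the same holds along a maximizing sequence up to vanishing errors, by the $C^{2,\alpha}$ bound. The equation and Lemma~\ref{lm:matrix}(ii) with $\theta=1$ show that the supremum is at most
\[
\sup_{r\ge0}\Bigl\{\ell r+\lambda C_1\Bigl(\frac{r^2}\delta+\delta\Bigr)-\frac{r^2}{8\delta}+C\delta\Bigr\}\le C\delta .
\]
Hence $w^\e(x)-w^\e(y)\le|x-y|^2/(2\delta)+C\delta$ for all $x,y,\delta$. The choice $\delta=|x-y|$ gives the Lipschitz bound.

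Next, let $\bar x$ be a maximum point of $w^\e-\Phi(\cdot-x_0)$. By Lemma~\ref{lm:matrix}(i),
\[
w^\e(x_0)\le w^\e(\bar x)-\Phi(\bar x-x_0)\le q(\bar x)+\lambda C_1(1+1/\delta)-\Phi(\bar x-x_0)\le q(x_0)+C(\delta+\lambda+\lambda/\delta).
\]
With $\delta=\sqrt\lambda$, and by symmetry, we get $|w^\e-q|\le C\sqrt\lambda$.

\emph{Step 3} (Passage to the limit). Along a subsequence, $w^\e\to w$ locally uniformly and $z^\e:=\nabla_p\phi^\e(x,\nabla w^\e)\to z$ weakly-$*$. Then $w-\lambda\Div z=q$. Since $\Div z^\e$ converges locally uniformly, an integration by parts shows that $z^\e\cdot\nabla w^\e\to z\cdot\nabla w$ in distributions. For fixed $p$ we may therefore pass to the limit, by weak lower semicontinuity, in
\[
\phi^\e(x,p)\ge\phi^\e(x,\nabla w^\e)+z^\e\cdot(p-\nabla w^\e).
\]
This gives $z\in\pa_p\phi(x,\nabla w)$ a.e. By Step 1 the whole family converges. The same compactness argument, applied to solutions of \eqref{res}, proves (iii).
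\end{proof}

We call $(w,f)$ a \emph{resolvent pair} if $w=J_\lambda q$ and $f=(w-q)/\lambda$ for some $\lambda$ and $q$ as above. Thus $f=\Div z$, and $f$ is continuous.

\subsection{Erosion by Wulff shapes}
Set $C_2:=C_1(1+(\Lambda+2)^2)$ and $c:=1/(8C_2)$. For $\delta\in(0,1]$ define
\begin{equation}\label{defR}
\rho:=(\Lambda+2)\delta,\qquad \bar k:=\frac1{4c\delta},\qquad
R(k):=\begin{cases}k-\delta\bigl(ck^2-\iota/c\bigr)&\text{if }k\le2\bar k,\\ R(2\bar k)&\text{if }k>2\bar k.\end{cases}
\end{equation}
The function $R$ is continuous and nondecreasing, $R(2\bar k)=\bar k+\iota\delta/c$, and $2\rho\le\delta/c$. These objects depend only on $N,\Lambda,\iota,\delta$.

A \emph{kernel} is a function $\Psi\in C^2(\R^N\times I)$, with $I$ an open interval, such that $\Psi(\xi,t)\to+\infty$ as $|\xi|\to\infty$, locally uniformly in $t$. Given a resolvent pair $(w,f)$, a kernel $\Psi$ and $\delta\in(0,1]$, set
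\begin{equation}\label{erosion}
\vp(x,t):=\min\bigl\{w(y)+\Psi(\xi,t)\,:\ y+\zeta+\xi=x,\ \zeta\in\delta W\bigr\}.
\end{equation}
This function is locally semiconcave. Where it is differentiable, its space-time gradient equals that of $\Psi$ at $(\xi,t)$, for any minimizer $(y,\zeta,\xi)$.

\begin{proposition}\label{pr:erosion}
Let $\OO$ be an open set at whose points all minimizers in \eqref{erosion} satisfy $|\xi|<2\delta$. Then at each point of $\OO$ some minimizer satisfies $f(y)\ge-\bar k$, and
\[
\bar f(x,t):=\max\bigl\{R(f(y))\,:\ (y,\zeta,\xi)\text{ is a minimizer and }f(y)\ge-\bar k\bigr\}
\]
is upper semicontinuous. For every continuous $\tilde f\ge\bar f$ and every $t$, we have $\Delta_\phi\vp(\cdot,t)\le\tilde f(\cdot,t)$ in the slice of $\OO$.
\end{proposition}

\begin{proof}
Upper semicontinuity holds because minimizers are locally bounded and limits of minimizers are minimizers. We fix $t$ and omit it from the notation.

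Let $w^\e$ be as in Proposition~\ref{pr:res}(ii). Then $f^\e:=(w^\e-q)/\lambda\to f$ locally uniformly. Let $P(\zeta):=\delta\,(\phi^\e(0,\cdot))^*(\zeta/\delta)$. Since $0\le\phi(0,\cdot)*\varrho_\e-\phi(0,\cdot)\le\Lambda\e$, we have
\[
-\Lambda\e\delta\le P(\zeta)-\frac{\dist(\zeta,\delta W)^2}{2\e\delta}\le0,\qquad D^2P=\delta^{-1}A_0(\nabla P)^{-1}.
\]
Set
\[
\vp^\e(x):=\min\{w^\e(y)+P(\zeta)+\Psi(\xi)\,:\,y+\zeta+\xi=x\}.
\]
If $x_\e\to x$, the minimizers for $\vp^\e(x_\e)$ are bounded, and their cluster points are minimizers for $\vp(x)$. In particular $\vp^\e\to\vp$ locally uniformly. On compact subsets of $\OO$, for small $\e$, all minimizers satisfy $|x-y|\le\rho$. The functions $\vp^\e$ are locally semiconcave uniformly in $\e$, so $\nabla\vp^\e\to\nabla\vp$ a.e.

Let $(y,\zeta,\xi)$ be a minimizer for $\vp^\e(x)$, and put $p:=\nabla P(\zeta)$ and $k:=f^\e(y)$. The function
\[
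(x',y')\mapsto\vp^\e(x')-w^\e(y')-P(x'-y'-\xi)
\]
has a maximum at $(x,y)$. Hence $\nabla w^\e(y)=p$ and $D^2w^\e(y)\ge-\delta^{-1}A_0(p)^{-1}$. By Lemma~\ref{lm:matrix}(i), $k\ge-2C_1/\delta\ge-\bar k$. Letting $\e\to0$ proves the first assertion.

Suppose now that $\vp^\e$ is twice differentiable at $x$, which is the case for a.e.\ $x$. Then $\nabla\vp^\e(x)=p$, and \eqref{matrix} holds with $X=D^2\vp^\e(x)$ and $Y=D^2w^\e(y)$. By Lemma~\ref{lm:matrix}(ii),
\[
\LL(x,p,X)\le\theta^2k+C_2\Bigl(\frac{(1-\theta)^2}\delta+\iota\delta\Bigr)\qquad\text{for all }\theta\in[0,2].
\]
If $k>2\bar k$, take $\theta=0$. If $|k|\le2\bar k$, take $\theta=1-2c\delta k$; then $\theta^2k\le k-2c\delta k^2$ and $C_2(1-\theta)^2/\delta\le c\delta k^2$. In both cases $\LL(x,p,X)\le R(k)$. Therefore
\[
\LL(x,\nabla\vp^\e,D^2\vp^\e)\le\tilde f+o(1)\qquad\text{a.e.\ on compact subsets of }\OO,
\]
where $o(1)$ is uniform as $\e\to0$.

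The Hessians of the mollifications of $\vp^\e$ are locally bounded above and converge a.e.\ to the pointwise Hessian. By Fatou's lemma, the field $z^\e:=\nabla_p\phi^\e(x,\nabla\vp^\e)$ thus satisfies $\Div z^\e\le\tilde f+o(1)$ in distributions. Any weak-$*$ limit $z$ of $z^\e$ satisfies $\Div z\le\tilde f$. Since $\nabla\vp^\e\to\nabla\vp$ a.e., the subgradient inequality passes to the limit and $z\in\pa_p\phi(x,\nabla\vp)$ a.e.
\end{proof}

A first application is a bound on the speed of propagation.

\begin{lemma}\label{lm:speed}
Let $r\in(0,1]$, $\delta:=r/(\Lambda+2)$ and $t_0\in\R$, and let $\Omega\subset\R^N$ be open. Let $\beta\ge1$ be a bound for $|F(x,t,\nu,\pm R(2\bar k))|$ on $\Omega\times[t_0,t_0+1]\times S^{N-1}$. Set $\tau:=\delta/(2\beta)$.
\begin{itemize}
\item[(i)] Let $q$ be bounded and Lipschitz, and let $\eta>0$. There is a continuous function $\vp$ on $\R^N\times[t_0,t_0+\tau]$ that is an upper barrier on $\Omega\times(t_0,t_0+\tau)$ and satisfies
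\[
\min_{\overline B_r(x)}q-\eta\le\vp(x,t)\le q(x)+\eta .
\]
\item[(ii)] If $t_0\ge0$, $B_{3r}(x_0)\subset\Omega$ and $u$ is a subsolution, then
\begin{equation}\label{speed}
u(x_0,t)\le\max_{\overline B_{2r}(x_0)}u(\cdot,t_0)\qquad\text{for }t_0\le t<t_0+\tau .
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
(i) Take $w=J_\lambda q$ with $\|w-q\|_\infty\le\eta/2$, and $\Gamma$ with $\Gamma\delta^3>\osc w$. Define $\vp$ by \eqref{erosion}, with
\[
\Psi(\xi,t):=\Gamma\bigl[(|\xi|-\delta+\beta(t-t_0))^+\bigr]^3+\frac\eta2(t-t_0).
\]
Comparing with $\xi=\zeta=0$, we see that all minimizers satisfy $|\xi|<2\delta$. Hence $|x-y|\le r$, and the bounds on $\vp$ follow. Proposition~\ref{pr:erosion} applies with $\tilde f=R(2\bar k)$. Since $\pa_t\Psi=\beta|\nabla\Psi|+\eta/2$, the function $\vp$ is an upper barrier.

(ii) Let $m$ be the right-hand side of \eqref{speed}. Choose $q\ge m$ with $q(x_0)=m$, and such that outside $B_r(x_0)$ it exceeds the maximum of $u$ on $\overline B_{2r}(x_0)\times[t_0,t_0+1]$. Then $u\le\vp+\eta$ on the bottom and on the sides of $\overline B_{2r}(x_0)\times[t_0,t_0+\tau]$. The function $\vp+\eta/(t_0+\tau-t)$ is also an upper barrier. Apply \eqref{maxpr} to it on $\overline B_{2r}(x_0)\times[t_0+\e,t_0+\tau-\e]$. Let $\e\to0$, using upper semicontinuity, and then let $\eta\to0$.
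\end{proof}

By F1), $\tau$ can be chosen independent of $x_0\in\R^N$ and of $t_0\in[0,T]$.

\section{The comparison principle}\label{sec:comp}

\subsection{Testing with resolvent pairs}
We first derive from Definition~\ref{def:sol} a pointwise property that is stable when $\phi$ varies. We say that an upper semicontinuous function $u$ has \emph{property} (T) for $(\phi,F)$ if the following holds.
\begin{itemize}
\item[(T)] Let $(w,f)$ be a resolvent pair, $\Psi$ a kernel on $\R^N\times I$, $\delta\in(0,1]$, and $D$ a nonempty compact subset of $\R^N\times(I\cap(0,\infty))$. Consider
\[
\Theta:=u(x,t)-w(y)-\Psi(\xi,t),\qquad (x,t)\in D,\quad y+\zeta+\xi=x,\quad \zeta\in\delta W.
\]
Assume that all maximum points of $\Theta$ satisfy $(x,t)\in\Int D$ and $|\xi|<2\delta$. Then one of them satisfies
\begin{equation}\label{T}
f(y)\ge-\bar k\qquad\text{and}\qquad \pa_t\Psi(\xi,t)\le H\bigl(x,t,\nabla\Psi(\xi,t),R(f(y))\bigr).
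\end{equation}
\end{itemize}

\begin{lemma}\label{lm:T}
Every subsolution has property {\rm(T)}. More generally, let $(\phi_n,F_n)\to(\phi,F)$, and let $u_n$ be a locally bounded sequence of subsolutions for $(\phi_n,F_n)$. Then the upper relaxed limit of $u_n$ has property {\rm(T)} for $(\phi,F)$.
\end{lemma}

\begin{proof}
Let $u$ be a subsolution. Let $(\hat\xi,\hat t)$ be the value of $(\xi,t)$ at some maximum point of $\Theta$, and add $|\xi-\hat\xi|^2+|t-\hat t|^2$ to $\Psi$. This retains exactly those maximum points where $(\xi,t)=(\hat\xi,\hat t)$, and it does not change the gradient $(\hat p,\hat a)$ of $\Psi$ there.

Define $\vp$ by \eqref{erosion}. The set $Z$ of maximum points of $u-\vp$ in $D$ is a compact subset of $\Int D$. At points of $Z$, the minimizers in \eqref{erosion} are maximum points of $\Theta$. So near $Z$ all minimizers have $(\xi,t)$ close to $(\hat\xi,\hat t)$, and Proposition~\ref{pr:erosion} applies in a neighborhood of $Z$.

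If \eqref{T} fails at all maximum points, then $\hat a>H(x,t,\hat p,\bar f(x,t))$ on $Z$. The function $\bar f$ is a decreasing limit of continuous functions. Since $Z$ is compact, the same strict inequality holds on $Z$ for one of them, say $\tilde f$. Near $Z$ the gradient of $\vp$ is close to $(\hat p,\hat a)$. Hence $\vp$ is an upper barrier near $Z$, with datum $\tilde f$. This contradicts \eqref{maxpr} on a small compact neighborhood of $Z$.

For the second statement, let $(w_n,f_n)$ be the resolvent pair for $\phi_n$ with the same $\lambda$ and $q$. By Proposition~\ref{pr:res} it converges locally uniformly to $(w,f)$, and $w_n$ is uniformly bounded. The Wulff shapes $W_n$ converge to $W$ in the Hausdorff distance. Define $\Theta_n$ with $u_n$, $w_n$ and $W_n$. Along a subsequence, $\max\Theta_n\to\max\Theta$, and all cluster points of maximum points of $\Theta_n$ are maximum points of $\Theta$. So the first statement applies to $\Theta_n$ for large $n$ in this subsequence, and \eqref{T} passes to the limit.
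\end{proof}

\subsection{The main estimate}
For bounded functions $u,v$ on $\R^N\times[0,\infty)$, set
\[
\mu(r,t):=\lim_{\sigma\searrow0}\ \sup\bigl\{u(x,t')-v(y,s')\,:\ |x-y|\le r,\ |t'-t|\le\sigma,\ |s'-t|\le\sigma\bigr\}.
\]
In the next theorem $b=b(t)\ge0$ is a smooth function, and $\|b\|:=\int_0^{T+1}b\,dt$. The case $b\ne0$ is needed only in Remark~\ref{rm:meas}.

\begin{theorem}\label{th:comp}
Let $u$ and $-v$ be bounded and upper semicontinuous, with property {\rm(T)} for $(\phi,F+b)$ and for $(\check\phi,\check F)$, respectively. For every $T>0$ there is $A\ge1$, depending only on $N$, $\Lambda$, $T$ and the constants in {\rm F2)}, such that
\[
\mu(r,t)\le\mu(Ar,0)\qquad\text{whenever } t\le T,\quad 0<r\le1/A,\quad \|b\|\le r.
\]
\end{theorem}

\begin{proof}
Let $L\ge1$ be a constant in F2) for the time interval $[0,T+1]$ and the number $c$ of \eqref{defR}. Let $t_0\in[0,T]$ and $t_1:=t_0+1/(4L)$. Let $\delta\in(0,1]$ with $4\|b\|\le\delta$. We shall prove that
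\begin{equation}\label{step}
\mu(\delta/2,\bar t)\le\mu\bigl((2\Lambda+3)\delta,t_0\bigr)\qquad\text{for }t_0<\bar t<t_1 .
\end{equation}
The theorem follows by iteration, with $A=(8\Lambda+12)^n$ for an integer $n>4LT$. Suppose that \eqref{step} fails for some $\bar t$.

\emph{Step 1} (Doubling the variables). Let $M(\xi,t,s)$ be the upper semicontinuous envelope of
\[
(\xi,t,s)\mapsto\sup\{u(x,t)-v(y,s)\,:\,x-y-\xi\in2\delta W\}.
\]
For $t\in[t_0,t_1]$ set $\alpha(t):=\delta-L\delta(t-t_0)-\int_{t_0}^tb$, so that $\delta/2\le\alpha\le\delta$. Fix $\Gamma$ with $\Gamma\delta^3>\osc u+\osc v+1$. For $\eta,\sigma>0$ consider
\[
\Pi(\xi,t,s):=\Gamma\bigl[(|\xi|-\alpha(t))^+\bigr]^3+\frac{(t-s)^2}{\sigma}+\frac{\eta}{t_1-t}
\]
on $\R^N\times[t_0,t_1)\times[t_0,t_0+1]$. Let $(\hat\xi,\hat t,\hat s)$ be a maximum point of $M-\Pi$. The maximum is at least $\mu(\delta/2,\bar t)-\eta/(t_1-\bar t)$. We fix $\eta\le t_1-\bar t$ so small that this number exceeds the right-hand side of \eqref{step}.

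At the maximum point $\Pi\le\osc u+\osc v+1$. Hence $|\hat\xi|<2\delta$ and $|\hat t-\hat s|\le C\sqrt\sigma$. If $\hat t=t_0$ or $\hat s=t_0$ along a sequence $\sigma\to0$, then $\limsup M(\hat\xi,\hat t,\hat s)\le\mu((2\Lambda+3)\delta,t_0)$, which is impossible. So for small $\sigma$ the maximum point is interior. At this point set
\[
\hat p:=\nabla_\xi\Pi,\qquad a_1:=\pa_t\Pi,\qquad a_2:=-\pa_s\Pi .
\]
Then
\begin{equation}\label{gap}
|\hat p|\le3\Gamma\delta^2,\qquad a_1-a_2\ge\bigl(L\delta+b(\hat t)\bigr)|\hat p|+\eta .
\end{equation}

\emph{Step 2} (Choice of a separating curvature). For $y\in\R^N$ and $|k|\le2\bar k$ define
\[
H^+(y,k):=b(\hat t)|\hat p|+\max_{|x-y|\le\rho}H(x,\hat t,\hat p,R(k)),\qquad
H^-(y,k):=\min_{|x-y|\le\rho}H(x,\hat s,\hat p,-R(-k)).
\]
Both functions are uniformly continuous and nondecreasing in $k$. In the notation of F2) we have $R(k)=k-e$ and $-R(-k)=k+e$, and $2\rho\le\delta/c$. By F1), F2) and \eqref{gap}, we can therefore fix $\sigma$ so small that
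\[
H^+-H^-\le a_1-a_2-\eta/2\qquad\text{everywhere.}
\]
Consider the strictly increasing function
\[
k\mapsto\tfrac12\bigl(H^+(y,k)+H^-(y,k)-a_1-a_2\bigr)+\frac{\eta k}{16\bar k},\qquad |k|\le2\bar k .
\]
Let $k(y)$ be its zero. If there is none, let $k(y):=2\bar k$ when the function is negative and $k(y):=-2\bar k$ when it is positive. The function increases at rate at least $\eta/(16\bar k)$, so $k(\cdot)$ is uniformly continuous. By construction,
\begin{equation}\label{separ}
\begin{aligned}
k(y)>-2\bar k&\quad\Longrightarrow\quad H^+(y,k(y))\le a_1-\eta/8,\\
k(y)<2\bar k&\quad\Longrightarrow\quad H^-(y,k(y))\ge a_2+\eta/8 .
\end{aligned}
\end{equation}

\emph{Step 3} (Separating the variables). Let $\hat M:=M(\hat\xi,\hat t,\hat s)$. Since $M$ is bounded and $\Pi$ is $C^2$, there is $\Gamma'>0$ such that, everywhere,
\[
M(\xi,t,s)\le\hat M+\hat p\cdot(\xi-\hat\xi)+a_1(t-\hat t)-a_2(s-\hat s)+\tfrac{\Gamma'}4\bigl(|\xi-\hat\xi|^2+|t-\hat t|^2+|s-\hat s|^2\bigr).
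\]
Introduce the kernels
\begin{align*}
\Psi_1(\xi,t)&:=\hat p\cdot(\xi-\hat\xi)+a_1(t-\hat t)+\Gamma'\bigl(|\xi-\hat\xi|^2+|t-\hat t|^2\bigr),\\
\Psi_2(\xi,s)&:=\hat p\cdot\xi-a_2(s-\hat s)+\Gamma'\bigl(|\xi|^2+|s-\hat s|^2\bigr),
\end{align*}
and the bounded Lipschitz functions
\begin{align*}
U_1(y)&:=\max\{u(y+\zeta+\xi,t)-\Psi_1(\xi,t)\,:\ \zeta\in\delta W,\ \xi\in\R^N,\ t\ge0\},\\
U_2(y)&:=\hat M+\min\{v(y-\zeta-\xi,s)+\Psi_2(\xi,s)\,:\ \zeta\in\delta W,\ \xi\in\R^N,\ s\ge0\}.
\end{align*}
Let $(\zeta_1,\xi_1,t)$ and $(\zeta_2,\xi_2,s)$ be optimal for $U_1(y)$ and $U_2(y)$. Since $\zeta_1+\zeta_2\in2\delta W$, the bound on $M(\xi_1+\xi_2,t,s)$ gives
\begin{equation}\label{coerc}
U_2(y)-U_1(y)\ge\tfrac{\Gamma'}2\bigl(|\xi_1-\hat\xi|^2+|t-\hat t|^2+|\xi_2|^2+|s-\hat s|^2\bigr).
\end{equation}
In particular $U_1\le U_2$. Taking $\zeta_1=\zeta_2$ and $\xi_2=0$ along a sequence that realizes $\hat M$, we see that $\inf(U_2-U_1)=0$.

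\emph{Step 4} (The intermediate function). Let $0<\e<\bar k/2$, and let $k_\e$ be a Lipschitz function with $|k_\e-k|\le\e$. For small $\lambda>0$ set
\[
q:=\tfrac12(U_1+U_2)-\lambda k_\e .
\]
Choose $y_0$ with $U_2(y_0)-U_1(y_0)<\lambda\e$. Then
\[
J_\lambda q(y_0)<U_1(y_0)+\lambda\e\qquad\text{or}\qquad J_\lambda q(y_0)>U_2(y_0)-\lambda\e .
\]

Assume the first alternative. To localize, let $\pi(y):=\min\{(|y|-n)^+,1\}$, and set
\[
w:=J_\lambda(q+\pi),\qquad f:=(w-q-\pi)/\lambda .
\]
By Proposition~\ref{pr:res}(iii) we can fix $n$ so large that $w(y_0)<U_1(y_0)+\lambda\e$. By Proposition~\ref{pr:res}(i),
\[
\sup(U_1-w)>-\lambda\e,\qquad U_1-w\le-\tfrac12(U_2-U_1)-\pi+C\sqrt\lambda ,
\]
with $C$ independent of $\lambda$ and $n$. For small $\lambda$ the supremum is therefore attained. Every maximum point $y$ satisfies $|y|\le n+1$ and $U_2(y)-U_1(y)\le C\sqrt\lambda$. Since $q+\pi\ge U_1-\lambda k_\e$, it also satisfies
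\begin{equation}\label{curv}
f(y)\le\frac{w(y)-U_1(y)}\lambda+k_\e(y)\le k(y)+2\e .
\end{equation}

The maximum points of $u(y+\zeta+\xi,t)-w(y)-\Psi_1(\xi,t)$ consist of such a point $y$ and an optimal triple for $U_1(y)$. By \eqref{coerc} they satisfy $|\xi-\hat\xi|+|t-\hat t|\le C\lambda^{1/4}$. For small $\lambda$ they thus have $|\xi|<2\delta$, and $(x,t)=(y+\zeta+\xi,t)$ lies in the interior of a compact set $D\subset\{t>0\}$. By (T), one of them satisfies $f(y)\ge-\bar k$ and
\[
\pa_t\Psi_1(\xi,t)\le H\bigl(x,t,\nabla\Psi_1(\xi,t),R(f(y))\bigr)+b(t)|\nabla\Psi_1(\xi,t)| .
\]
By \eqref{curv}, $k(y)>-2\bar k$. Also $|x-y|\le\rho$. Using \eqref{curv}, monotonicity and F1), we get
\[
a_1\le H^+(y,k(y))+o(1),
\]
where $o(1)$ tends to zero, uniformly in $y$, as $\lambda\to0$ and then $\e\to0$. This contradicts \eqref{separ}.

In the second alternative take $w:=J_\lambda(q-\pi)$ and $f:=(w-q+\pi)/\lambda$. At the maximum points of $w-U_2$ we find in the same way that $f(y)\ge k(y)-2\e$ and $|\xi|+|s-\hat s|\le C\lambda^{1/4}$. Apply (T) to $-v$, with the resolvent pair $(-w,-f)$, the kernel $\Psi_2(-\xi,s)$ and the Wulff shape $-W$ of $\check\phi$. We obtain such a point $y$ with $f(y)\le\bar k$, hence $k(y)<2\bar k$, and with $a_2\ge H^-(y,k(y))-o(1)$. This again contradicts \eqref{separ}.
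\end{proof}

\begin{corollary}\label{co:comp}
Let $u$ be a subsolution for $(\phi,F+b)$ and $v$ a supersolution for $(\phi,F)$. Assume that $u(x,0)-v(y,0)\le\omega(|x-y|)$ for all $x,y$, where $\omega\ge0$ is nondecreasing. Then
\[
u(x,t)-v(y,t)\le\omega(5Ar)\qquad\text{whenever } t\le T,\quad 0<r\le1/A,\quad |x-y|\le r,\quad \|b\|\le r.
\]
In particular, if $b=0$ and $u(\cdot,0)\le u^0\le v(\cdot,0)$ for a uniformly continuous $u^0$, then $u\le v$.
\end{corollary}

\begin{proof}
Truncating $u$ and $v$ at the same levels preserves the hypotheses, by Lemma~\ref{lm:basic}(ii). So we may assume that they are bounded. By \eqref{speed} and its symmetric version, $\mu(r,0)\le\omega(5r)$ for $r\le1$. Now apply Lemma~\ref{lm:T} and Theorem~\ref{th:comp}.
\end{proof}

\section{Existence and uniqueness of the level set flow}\label{sec:ex}

\subsection{The main theorem}

\begin{theorem}\label{th:main}
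Assume {\rm A1)--A3)}, {\rm F1)} and {\rm F2)}, and let $u^0$ be uniformly continuous on $\R^N$. Then there is a unique solution $u$, in the sense of Definition~\ref{def:sol}, with $u(\cdot,0)=u^0$. It is uniformly continuous on $\R^N\times[0,T]$ for every $T$, and Lipschitz in $x$ there if $u^0$ is Lipschitz. Moreover:

{\rm (i) (Comparison)} Every subsolution that is initially below $u^0$ stays below $u$. Every supersolution that is initially above $u^0$ stays above $u$.

{\rm (ii) (Stability)} Let $(\phi_n,F_n)\to(\phi,F)$, and let $u_n^0$ be uniformly continuous functions converging locally uniformly to $u^0$. Then the corresponding solutions $u_n$ converge locally uniformly to $u$.

{\rm (iii) (Geometricity)} For every $s\in\R$, the set $\{u\le s\}$ depends only on $\{u^0\le s\}$, and the set $\{u<s\}$ depends only on $\{u^0<s\}$.

{\rm (iv) (Generic non-fattening)} For all but countably many $s$,
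\begin{equation}\label{nonfat}
\overline{\{u<s\}}=\{u\le s\}\qquad\text{and}\qquad\overline{\{u>s\}}=\{u\ge s\}.
\end{equation}
\end{theorem}

\begin{proof}
Let $\omega$ be a modulus of continuity of $u^0$. Uniqueness, (i) and the continuity in space follow from Corollary~\ref{co:comp}. The uniform continuity in time then follows from \eqref{speed} and its symmetric version.

\emph{Step 1} (Existence for bounded $u^0$). Let $\mathcal S$ be the family of subsolutions $v\ge\inf u^0$ with $v(\cdot,0)\le u^0$. It contains the constant $\inf u^0$. Iterating \eqref{speed} shows that its members are at most $\sup u^0$. Let $u$ be the upper semicontinuous envelope of $\sup\mathcal S$. It is a subsolution by Lemma~\ref{lm:basic}(i), and $u(\cdot,0)\le u^0$ by \eqref{speed}. So $u$ is the largest element of $\mathcal S$. Let $u_*$ be its lower semicontinuous envelope.

We claim that $u_*(\cdot,0)\ge u^0$. Fix $r\in(0,1]$ and $\eta>0$, and let $q$ be Lipschitz with $|q-u^0|\le\eta$. The symmetric version of Lemma~\ref{lm:speed}(i) gives a lower barrier $\vp$ on $\R^N\times(0,\tau)$, continuous up to $t=0$, with
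\[
u^0-2\eta\le\vp\le u^0+\omega(r)+2\eta .
\]
For large $C$, the lower barrier $\vp-\omega(r)-2\eta-Ct$ is less than $\inf u^0$ when $t\ge\tau/2$. By Lemma~\ref{lm:basic}(iv), its maximum with $\inf u^0$, extended by $\inf u^0$ for $t\ge\tau$, belongs to $\mathcal S$. Hence $u_*(\cdot,0)\ge u^0-\omega(r)-4\eta$, and the claim follows.

Suppose that $u_*$ is not a supersolution. Then there are a lower barrier $\vp$ and a compact set $D\subset\{t>0\}$ such that, after adding a constant to $\vp$, we have $\vp<u_*$ on $\pa D$ and $\vp>u_*$ at an interior point. By Lemma~\ref{lm:basic}(iv), replacing $u$ by $\max\{u,\vp\}$ in $D$ gives an element of $\mathcal S$. This element exceeds $u$ somewhere, a contradiction. So $u_*$ is a supersolution. By Corollary~\ref{co:comp}, $u\le u_*$, and $u$ is a solution.

\emph{Step 2} (Existence for unbounded $u^0$). Let $\tilde u$ be the solution with datum $\arctan u^0$. Iterating \eqref{speed} and its symmetric version shows that $|\tilde u|<\pi/2$ everywhere. By Lemma~\ref{lm:basic}(ii), applied on each compact set, $\tan\tilde u$ is the required solution.

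\emph{Step 3} (Stability). Composing with $\arctan$, we may assume that all the functions are uniformly bounded. The upper relaxed limit $\bar u$ of $u_n$ has property (T) by Lemma~\ref{lm:T}. Fix $r\in(0,1]$. Since $F_n\to F$ locally uniformly, one value of $\beta$ serves in Lemma~\ref{lm:speed} on every bounded set, for all large $n$ depending on the set. Hence there is $\tau>0$ such that
\[
\bar u(x,t)\le u^0(x)+\omega(3r)\qquad\text{for all }x\in\R^N\text{ and }t<\tau .
\]
For the pair $(\bar u,u)$ this gives $\mu(r,0)\to0$ as $r\to0$. By Theorem~\ref{th:comp}, $\bar u\le u$. By symmetry the lower relaxed limit is at least $u$, and (ii) follows.

\emph{Step 4} (Conclusion). Let $v$ be the solution with a uniformly continuous datum $v^0$ such that $\{v^0\le s\}=\{u^0\le s\}$. For $s'>s$, the sets $\{u^0\ge s'\}$ and $\{v^0\le s\}$ are at positive distance. Apply Corollary~\ref{co:comp} to the subsolution $\chi_{\{u\ge s'\}}$ and the supersolution $\chi_{\{v>s\}}$. We get $\{u\ge s'\}\subset\{v>s\}$. Letting $s'\searrow s$ gives $\{v\le s\}\subset\{u\le s\}$. Exchanging $u$ and $v$ gives equality, and the open sublevel sets are treated by symmetry. This proves (iii).

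If \eqref{nonfat} fails, then $s$ is a local extreme value of $u$. A real function on a separable metric space has at most countably many such values. This proves (iv).
\end{proof}

\subsection{Barrier versus viscosity solutions}

\begin{proposition}\label{pr:visc}
Assume in addition that $\nabla_p\phi$ is of class $C^1$ on $\R^N\times(\R^N\setminus\{0\})$ and that $|F|\le C(1+|k|)$. Then every solution is a viscosity solution of \eqref{pde} in the usual sense.
\end{proposition}

\begin{proof}
Let $\vp$ be smooth, and let $u-\vp$ have a strict local maximum at $(x_0,t_0)$, with $t_0>0$. Suppose first that $\nabla\vp(x_0,t_0)\ne0$. If the viscosity inequality fails, then $\vp$ is an upper barrier near $(x_0,t_0)$, with $f=\Div\nabla_p\phi(x,\nabla\vp)$. This contradicts \eqref{maxpr}.

When $\nabla\vp(x_0,t_0)=0$, it is enough to treat the case $D^2\vp(x_0,t_0)=0$ and to show that $\pa_t\vp(x_0,t_0)\le0$; see \cite[Proposition 2.2]{BG} and \cite[Chapter 2]{Giga}. By the growth assumption, in Lemma~\ref{lm:speed} we can take $\tau>c'r^2$ with $c'>0$ independent of $r$. Therefore
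\[
u(x_0,t_0)\le\max_{\overline B_{2r}(x_0)}u(\cdot,t_0-c'r^2)\le u(x_0,t_0)-c'r^2\pa_t\vp(x_0,t_0)+o(r^2),
\]
which gives the claim. The supersolution property follows by symmetry.
\end{proof}

\section{Minimizing movements}\label{sec:ATW}

\subsection{The ATW scheme}
In this section we also assume:
\begin{itemize}
\item[F3)] $F(x,t,\nu,\cdot)$ is a bijection of $\R$ for all $(x,t,\nu)$.
\end{itemize}
Define $K$ by $F(x,t,\nu,-K(x,t,\nu,V))=-V$, so that \eqref{law} reads $\kappa_\phi+K(x,t,\nu,V)=0$. The function $K$ is continuous and increasing in $V$. It tends to $\pm\infty$ as $V\to\pm\infty$, locally uniformly in the other variables.

We need a substitute for the signed distance that makes sense without convexity of the mobility. The following one is suggested by Hopf's formula for convex sets. For a closed set $E\ne\emptyset,\R^N$ and a time step $h>0$, let
\begin{equation}\label{dissip}
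d^{h,t}_E(x):=\inf_{Q}\ \max_{|\nu|=1}K\Bigl(x,t,\nu,\frac1h\min_{y\in Q}\,(x-y)\cdot\nu\Bigr),
\end{equation}
where $Q$ ranges over the nonempty compact convex subsets of $E$.

For the law \eqref{linear} with $\psi$ a norm, $K=V/\psi(\nu)+g$. The maximum in \eqref{dissip} then equals $g+d_Q/h$, where $d_Q$ is the signed distance from $Q$ in the polar norm $\psi^\circ$. Take for $Q$ a nearest point of $E$ if $x\notin E$, and the largest closed $\psi^\circ$-ball in $E$ centered at $x$ if $x\in E$. This shows that $d^{h,t}_E=g(\cdot,t)+d_E/h$, which is the usual ATW term.

In general we only use two bounds, for $r\ge0$ in the first and $r>0$ in the second:
\begin{align}
\overline B_r(y)\subset E&\quad\Longrightarrow\quad d^{h,t}_E(x)\le\max_{|\nu|=1}K\Bigl(x,t,\nu,\frac{(x-y)\cdot\nu-r}h\Bigr),\label{in}\\
B_r(y)\cap E=\emptyset&\quad\Longrightarrow\quad d^{h,t}_E(x)\ge\min_{|\nu|=1}K\Bigl(x,t,\nu,\frac{(x-y)\cdot\nu+r}h\Bigr).\label{out}
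\end{align}
The first is immediate. The second follows by separating $Q$ from $B_r(y)$ by a hyperplane. They are exchanged by the symmetry $(\phi,F,E,d)\mapsto(\check\phi,\check F,E^c,-d)$. They also show that the upper semicontinuous function $d^{h,t}_E$ is locally bounded.

Given a closed set $E^0$, put $E_h^0:=E^0$. If $E_h^j$ is $\emptyset$ or $\R^N$, put $E_h^{j+1}:=E_h^j$. Otherwise let $E_h^{j+1}$ be \emph{any} minimizer, with respect to compactly supported perturbations, of
\begin{equation}\label{scheme}
E\mapsto\int_{\pa^*E}\phi(x,\nu_E)\,d\mathcal H^{N-1}+\int_E d^{h,jh}_{E_h^j}\,dx .
\end{equation}
Such minimizers exist: minimize in large balls and pass to the limit by compactness in $BV_{loc}$. By the usual density estimates (see \cite{ATW,CDM}), a minimizer agrees a.e.\ with the support of the measure $\chi_E\,dx$. We always use this closed representative. Finally set
\[
E_h:=\{(x,t)\,:\,t\ge0,\ x\in E_h^{[t/h]}\}.
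\]

\subsection{Discrete comparison with barriers}

\begin{lemma}\label{lm:step}
Let $\vp$ be an upper barrier on $\OO$, let $\NN\subset\OO$ be compact, and let $s\in\R$. Set
\[
S(t):=\{x:(x,t)\in\OO,\ \vp(x,t)<s\},\qquad \NN(t):=\{x:(x,t)\in\NN\}.
\]
Then the following holds for all small $h$, all $j\ge0$ and $t=(j+1)h$. If $S(t-h)\subset E_h^j$ and $S(t)\setminus E_h^{j+1}\subset\NN(t)$, then $S(t)\subset E_h^{j+1}$. The symmetric statement holds for lower barriers and the complements of the sets $E_h^j$.
\end{lemma}

\begin{proof}
We may assume that $E_h^j\ne\R^N$ and that $S(t)\cap\NN(t)\ne\emptyset$. Write $d:=d^{h,t-h}_{E_h^j}$.

\emph{Step 1.} We claim that, for small $h$,
\begin{equation}\label{claim}
d(x)<-f(x,t)\qquad\text{for all }x\in S(t)\cap\NN(t).
\end{equation}
Let $(p,a)$ be a supergradient at $(x,t)$ as in \eqref{supergrad}. It is bounded uniformly on $\NN$. By semiconcavity there are $r_0,C>0$, uniform on $\NN$, such that
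\[
\vp(x',t-h)\le\vp(x,t)+p\cdot(x'-x)-ah+C(|x'-x|^2+h^2)\qquad\text{for }|x'-x|\le r_0,\ h\le r_0 .
\]
The right-hand side is at most $\vp(x,t)$ on the ball $\overline B_r(y)$, where
\[
y:=x-\frac p{2C},\qquad r^2:=\frac{|p|^2}{4C^2}+\frac{h(a-Ch)}C .
\]
By \eqref{supergrad}, $a\ge\eta/2$ when $|p|$ is small. So $r^2>0$ for small $h$. After enlarging $C$, the ball lies in $\overline B_{r_0}(x)$ for small $h$, and hence in $S(t-h)\subset E_h^j$. In particular $E^j_h\neq\emptyset$. By \eqref{in} there is a unit vector $\nu$ such that
\[
d(x)\le K(x,t-h,\nu,V),\qquad V:=\frac{p\cdot\nu-|p|}{2Ch}-\frac{a-Ch}{Cr+|p|/2}.
\]

Suppose that \eqref{claim} fails along a sequence $h\to0$. We may assume that $(x,t,p,a)\to(x_0,t_0,p_0,a_0)$. Since $K(x,t-h,\nu,V)\ge-f(x,t)$, the numbers $V$ are bounded below. If $p_0=0$, then $a_0\ge\eta$ and $r\to0$, so $V\to-\infty$. Hence $p_0\ne0$. The lower bound on $V$ then forces $\nu\to\nu_0:=p_0/|p_0|$, and $\limsup V\le-a_0/|p_0|$. We obtain
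\[
-f(x_0,t_0)\le K(x_0,t_0,\nu_0,-a_0/|p_0|).
\]
By the definition of $K$, this means $a_0\le H(x_0,t_0,p_0,f(x_0,t_0))$, contrary to \eqref{supergrad}.

\emph{Step 2.} Let $\Omega$ be an open neighborhood of $\NN(t)$, compactly contained in the slice of $\OO$. Set $\mathcal J(v):=\int_\Omega\phi(x,-Dv)$ for $v\in BV(\Omega)$. On $\Omega$ let
\[
v:=\min\{(s-\vp(\cdot,t))^+,1\},\qquad \chi:=\chi_{E_h^{j+1}},\qquad \vartheta:=(v-\chi)^+ .
\]
The set $\{\vartheta>0\}$ is contained in $S(t)\cap\NN(t)$. By minimality and the coarea formula,
\[
\mathcal J(\chi)\le\mathcal J(\chi\vee v)+\int d\,\vartheta\,dx .
\]
The field $z$ of the barrier belongs to $\pa_p\phi(x,-\nabla v)$ a.e., because $\pa_p\phi(x,p)\subset\pa_p\phi(x,0)$. For $0\le\vartheta'\in C_c^\infty(\Omega)$ we thus have
\[
\mathcal J(v-\vartheta')\ge\mathcal J(v)+\int z\cdot\nabla\vartheta'\,dx\ge\mathcal J(v)-\int f\vartheta'\,dx .
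\]
Take for $\vartheta'$ the mollifications of $\vartheta$. Then $v-\vartheta'$ converges strictly in $BV(\Omega)$ to $\chi\wedge v$. Reshetnyak's continuity theorem gives
\[
\mathcal J(v)\le\mathcal J(\chi\wedge v)+\int f\,\vartheta\,dx .
\]
Add this to the minimality inequality and use the submodularity of $\mathcal J$. We get $\int(d+f)\vartheta\,dx\ge0$. By \eqref{claim}, $\vartheta=0$ a.e. Thus the open set $S(t)$ is contained in $E_h^{j+1}$ up to a null set, and therefore everywhere.

The symmetric statement is proved in the same way, with \eqref{out} in place of \eqref{in}. In the last line one uses that an open set meeting $E_h^{j+1}$ in a null set is disjoint from it, by our choice of representative.
\end{proof}

\subsection{Convergence of the ATW scheme}

\begin{theorem}\label{th:ATW}
Assume {\rm A1)--A3)} and {\rm F1)--F3)}. Let $u$ be the solution with uniformly continuous datum $u^0$. Let $s\in\R$, and let $E^0$ be a closed set with $\{u^0<s\}\subset E^0\subset\{u^0\le s\}$. Then, for any choice of the minimizers in \eqref{scheme}:
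\begin{itemize}
\item[(i)] every compact subset of $\{u<s\}$ is contained in $E_h$ for small $h$;
\item[(ii)] every compact subset of $\{u>s\}$ is disjoint from $E_h$ for small $h$.
\end{itemize}
If \eqref{nonfat} holds, as it does for all but countably many $s$, then $E_h$ and its complement converge in the Kuratowski sense to $\{u\le s\}$ and $\{u\ge s\}$, respectively.
\end{theorem}

\begin{proof}
By symmetry it suffices to prove (i), and the last assertion is a direct consequence of (i) and (ii). Let $\bar u$ be the upper relaxed limit of $1-\chi_{E_h}$ as $h\to0$. It takes the values $0$ and $1$. Every compact subset of $\{\bar u=0\}$ lies in $E_h$ for small $h$.

\emph{Step 1} ($\bar u$ is a subsolution). Otherwise there are an upper barrier $\vp$ and a compact set $D\subset\{t>0\}$ with
\[
\max_D(\bar u-\vp)=0>\max_{\pa D}(\bar u-\vp).
\]
At a maximum point $(x_0,t_0)$ we have $\bar u=\vp=1$, since $\vp$ has no local minimum. Choose $s'>1$ such that $\bar u-\vp<1-s'$ on $\pa D$. Let $\NN\subset\Int D$ be a compact neighborhood of $D\cap\{\bar u-\vp\ge1-s'\}$. On the compact set $(D\setminus\Int\NN)\cap\{\vp\le s'\}$ we have $\bar u<1$. So this set lies in $E_h$ for small $h$.

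Apply Lemma~\ref{lm:step} with $\OO=\Int D$ and the level $s'$. Since $S(0)=\emptyset$, induction gives $S(jh)\subset E_h^j$ for all $j$. As $\vp(x_0,t_0)<s'$, a fixed neighborhood of $(x_0,t_0)$ lies in $E_h$ for small $h$. This contradicts $\bar u(x_0,t_0)=1$.

\emph{Step 2} (Initial datum). Let $\overline B_{2r}(x_0)\subset E^0$, with $r\le1$. Let $\vp$ be given by Lemma~\ref{lm:speed}(i) with $\Omega=\R^N$, $t_0=-\tau/2$, $\eta=1/4$ and $q=\min\{|x-x_0|/r,1\}$. The sets $S(t)=\{\vp(\cdot,t)<1/2\}$ satisfy
\[
B_{r/4}(x_0)\subset S(t)\subset B_{2r}(x_0).
\]
Apply Lemma~\ref{lm:step} with $\NN=\overline B_{2r}(x_0)\times[0,\tau/4]$. By induction, $B_{r/4}(x_0)\times[0,\tau/4]\subset E_h$ for small $h$. Hence $\bar u(\cdot,0)=0$ on $\Int E^0\supset\{u^0<s\}$.

\emph{Step 3} (Conclusion). Let $\theta(r):=\min\{1,(1+r-s)^+\}$. By Step 2, $\bar u(\cdot,0)\le\theta\circ u^0$. Corollary~\ref{co:comp} gives $\bar u\le\theta\circ u$. On $\{u<s\}$ we have $\theta\circ u<1$, so $\bar u=0$ there.
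\end{proof}

\section{Concluding remarks}

\begin{remark}[Comparison with other notions of solution]
Let $F$ have at most linear growth in $k$. By Proposition~\ref{pr:visc} and the classical uniqueness theorem \cite{GGIS}, our solution is the viscosity solution when the surface tension is smooth and elliptic and the law is translation invariant up to a Lipschitz forcing term. By Theorem~\ref{th:main}(ii), any locally uniform limit of such flows, with converging data, is then our solution. The solutions of \cite{CMNP} are limits of this kind \cite{CMNP2}, and so are those of \cite{GP3}. They therefore coincide with ours whenever the forcing satisfies F1). In particular, Definition~\ref{def:sol} characterizes intrinsically the solutions that \cite{CMNP} defines by approximation of the mobility.
\end{remark}

\begin{remark}[Forcing terms that are measurable in time]\label{rm:meas}
Let $F=F_0+g(x,t,\nu)$, where $F_0$ satisfies F1) and F2). Assume that $g$ is bounded and uniformly Lipschitz in $x$. Assume also that $t\mapsto g(\cdot,t,\cdot)$ is strongly measurable with values in the bounded uniformly continuous functions. The time mollifications $g_n$ converge to $g$ in $L^1(0,T;L^\infty)$ for every $T$, and $F_0+g_n$ satisfies F2) uniformly in $n$. Apply Corollary~\ref{co:comp} with a smooth $b\ge\sup_{x,\nu}|g_n-g_m|$. It shows that the corresponding solutions converge uniformly on $\R^N\times[0,T]$, to a limit that does not depend on the mollification.

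For the forcing terms of \cite{CMNP}, strong measurability is no restriction if $u^0$ is constant outside a ball. Indeed, by \eqref{speed} the solutions stay constant outside a fixed larger ball up to time $T$. A barrier cannot touch a locally constant function, so $g$ may be cut off beyond that ball. We do not treat general measurable forcing for unbounded fronts, nor the ATW scheme with measurable forcing. For the law \eqref{linear} with $\phi$ and $\psi$ norms, both are covered by \cite{CMNP}.
\end{remark}

\begin{remark}[Rotating facets]
Assumption A2) forces all the functions $\phi(x,\cdot)$ to be singular in the same directions. It excludes, for instance, $\phi(x,p)=\phi_0(O(x)p)$ with $\phi_0$ crystalline and $O(x)$ a nonconstant rotation. Definition~\ref{def:sol} still makes sense in that case, but the proof of Lemma~\ref{lm:matrix} does not apply. We do not know whether the comparison principle holds.
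\end{remark}

\end{document}
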